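\documentclass[11pt,oneside]{amsart}
\usepackage[top=25mm,bottom=25mm,left=20mm,right=20mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,dsfont}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\NN}{\mathbb N}\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}\newcommand{\PP}{\mathbb P}\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}\newcommand{\calA}{\mathcal A}
\newcommand{\fa}{\mathfrak a}\newcommand{\ft}{\mathfrak t}\newcommand{\fS}{\mathfrak S}
\newcommand{\ind}[1]{\mathds 1_{#1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rad}{rad}\DeclareMathOperator{\den}{den}\DeclareMathOperator{\lcm}{lcm}

\begin{document}
\title[Lacunary spherical averages along integers and primes]{The critical exponent for lacunary spherical ergodic averages along integers and multi-dimensional subsets of primes}
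\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37A30 (Primary), 42B25, 11P55}
\keywords{discrete lacunary spherical maximal function, ergodic average along primes, circle method}

\begin{abstract}
We study ergodic averages over the solutions of $|y_1|^m+\dots+|y_k|^m=\lambda$, where each variable is restricted to the integers or to the primes and $\lambda$ runs through a lacunary sequence. For $k$ large in terms of $m$, and $k\ge5$ when $m=2$, we prove that the maximal and pointwise ergodic theorems hold on $L^s$ for all such sequences if and only if $s>\frac{k-1}{k-2}$. In particular, this is the critical exponent of the discrete lacunary spherical maximal function, which was known to lie between $\frac k{k-1}$ and $\frac{k+1}{k-1}$.
\end{abstract}
\maketitle

\section{Introduction}
Averages over the integer and prime points \emph{inside} a dilated convex body satisfy maximal, jump and oscillation inequalities on $L^s$ for every $s>1$, by the work of Trojan \cite{Troj} and of Mehlhop and S{\l}omian \cite{MS}. This paper concerns the points on the \emph{boundary}. If all dilates are allowed, a point mass shows that $s$ cannot be close to $1$. Along a lacunary sequence of dilates this obstruction disappears, and in the continuous setting every $s>1$ is then allowed. In the discrete setting an arithmetic obstruction remains, and its size has been unknown even for spheres in $\ZZ^k$. We determine it for spheres of every degree and for every mixture of integer and prime variables.

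\subsection{Statement of results}
Fix integers $m\ge2$ and $k',k''\ge0$, put $k=k'+k''$, and assume throughout that
\begin{equation}\label{dim}
k\ge k_m:=\min\{2^m+1,\ m^2+m+3\}.
\end{equation}
Thus $k_2=5$, and always $k\ge2m+1$. Let $S_1,\dots,S_k$ be commuting invertible measure preserving transformations of a $\sigma$-finite measure space $(X,\mu)$, and write $S^y=S_1^{y_1}\cdots S_k^{y_k}$. With $\PP$ the set of primes, let
\[
\Sigma_\lambda:=\{y\in\ZZ^{k'}\times(\pm\PP)^{k''}:|y_1|^m+\dots+|y_k|^m=\lambda\},\qquad w(y):=\prod_{i>k'}\log|y_i|.
\]
The averages we consider are
\[
\calA_\lambda f(x):=\frac1{\vartheta(\lambda)}\sum_{y\in\Sigma_\lambda}f(S^yx)w(y),\qquad\vartheta(\lambda):=\sum_{y\in\Sigma_\lambda}w(y).
\]
A sequence $(\lambda_j)$ of positive integers is \emph{admissible} if
\[
\inf_j\lambda_{j+1}/\lambda_j>1\qquad\text{and}\qquad\inf_j\vartheta(\lambda_j)\lambda_j^{1-k/m}>0.
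\]
The second condition says that there are as many solutions as expected. It is automatic for ordinary spheres ($m=2$, $k''=0$). In general it holds for all large $\lambda$ in an arithmetic progression, see Section~\ref{sec:dens}. Our main results are the following two theorems, in which
\[
s_k:=\frac{k-1}{k-2}.
\]

\begin{theorem}\label{thm:pos}
Let $(\lambda_j)$ be admissible and let $s>s_k$. There is a constant $C$, independent of the measure preserving system, such that
\[
\big\|\sup_j|\calA_{\lambda_j}f|\big\|_{L^s(X,\mu)}\le C\|f\|_{L^s(X,\mu)},\qquad f\in L^s(X,\mu).
\]
\end{theorem}

\begin{theorem}\label{thm:neg}
There is an admissible sequence $(\lambda_j)$, which may be taken to grow faster than any prescribed rate, with the following property. For every free measure preserving action of $\ZZ^k$ on a standard probability space there is a non-negative $f\in L^{s_k}$ such that
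\[
\limsup_{j\to\infty}\calA_{\lambda_j}f=\infty\qquad\text{almost everywhere}.
\]
\end{theorem}

The proof of Theorem~\ref{thm:pos} uses the circle method, the sampling principle of Magyar, Stein and Wainger \cite{MSW}, and a splitting into $\ell^1$ and $\ell^2$ parts in the manner of Bourgain and Ionescu \cite{Ion}. Near $\ell^1$ we use moments of divisor sums, an idea of Bourgain that Kesler, Lacey and Mena \cite{KLM} brought to this problem. Two further ingredients give the sharp exponent. First, we remove the means from the local factors of the singular series. Different moduli then act on almost disjoint sets of frequencies, which saves a square root on $\ell^2$. Second, we separate the $p$-adic points at which the curvature vanishes, and show that their small mass makes up for their poor Fourier decay. Theorem~\ref{thm:neg} builds on an example of Zienkiewicz (see \cite{H,CH}). Instead of a large gain at one modulus, we collect a gain of $1+1/p$ at every prime $p$.

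An action on a probability space is \emph{totally ergodic} if every subgroup of finite index acts ergodically.

\begin{corollary}\label{cor}
Let $s\in[1,\infty)$. Each of the following statements holds for all admissible sequences if and only if $s>s_k$.
\begin{itemize}
\item[(i)] \textit{(Maximal ergodic theorem)} In every system, $f\mapsto\sup_j|\calA_{\lambda_j}f|$ is bounded on $L^s$.
\item[(ii)] \textit{(Discrete maximal theorem)} For the shifts on $\ZZ^k$, this operator is of weak type $(s,s)$.
\item[(iii)] \textit{(Pointwise ergodic theorem)} For every totally ergodic action on a probability space and every $f\in L^s$, the averages $\calA_{\lambda_j}f$ converge to $\int f\,d\mu$ almost everywhere.
\end{itemize}
\end{corollary}

We add some comments.
\begin{enumerate}
\item For $m=2$ and $k''=0$, the operator in (ii) is the discrete lacunary spherical maximal function. To our knowledge, the best earlier results are boundedness for $s>\frac{k+1}{k-1}$ \cite{AM} and unboundedness, for a suitable sequence, when $s<\frac k{k-1}$ \cite{H,CH}. Neither exponent is the threshold, since
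\[
\frac k{k-1}<\frac{k-1}{k-2}<\frac{k+1}{k-1}.
\]
\item The exponent $s_k$ depends neither on the degree nor on the number of prime variables. In contrast, the supremum over all $\lambda$ requires $s>\frac k{k-m}$.
\item The jump and oscillation inequalities of \cite{MS} have no counterpart for general admissible sequences. Indeed, for the sequence in Theorem~\ref{thm:neg} the averages already diverge for the shifts on $(\ZZ/p\ZZ)^k$ with $p$ large. This is also the reason for assuming total ergodicity in (iii).
\end{enumerate}

\subsection{Historical background}
In the late 1980s Bourgain \cite{B} used the circle method to prove pointwise ergodic theorems along polynomials and primes. Wierdl \cite{W} extended the theorem along the primes to all $s>1$. For polynomial averages over multi-dimensional subsets of primes, variational estimates were proved in \cite{Troj}, and the endpoint jump and oscillation inequalities in \cite{MS}.

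In 2002, Magyar, Stein and Wainger \cite{MSW} proved that for $k\ge5$ the maximal function over all spheres in $\ZZ^k$ is bounded exactly when $s>\frac k{k-2}$. Ionescu \cite{Ion} added the restricted weak type endpoint. Magyar \cite{Mag} obtained an $L^2$ ergodic theorem for forms of higher degree in many variables. Anderson, Cook, Hughes and Kumchev \cite{ACHK} treated prime points on spheres of any degree.

On $\RR^k$ the lacunary spherical maximal function is bounded for all $s>1$, by results of C.~Calder\'on and of Coifman and Weiss; see also \cite{DR}. Hughes \cite{H} began the study of sparse sets of radii in $\ZZ^k$. Zienkiewicz observed that the continuous theorem does not carry over: a sequence that meets every residue class forces $s\ge\frac k{k-1}$. This made $\frac k{k-1}$ the natural candidate for the threshold. Cook \cite{C} showed that some highly divisible sequences do allow every $s>1$.

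For arbitrary lacunary sequences, Kesler, Lacey and Mena \cite{KLM} reached $s>\frac{k-2}{k-3}$ in 2019. Cook and Hughes \cite{CH} proved positive and negative results for forms of higher degree. Anderson and Madrid \cite{AM} used the Kloosterman refinement to obtain $s>\frac{k+1}{k-1}$ for spheres with $k\ge4$.

\section{Notation and necessary tools}
\subsection{Basic notation}
We write $e(x)=e^{2\pi ix}$ and $F(y)=y_1^m+\dots+y_k^m$, and we always put $N=\lambda^{1/m}$. Constants implied by $\lesssim$ may depend on $k,m$, the sequence $(\lambda_j)$, the Lebesgue exponents and the auxiliary parameters $\eps,\delta,B,C$. Estimates containing $\eps$ hold for every $\eps>0$. The letter $p$ denotes a prime. The letters $R,Q,D,U,L$ denote powers of two, and $r\sim R$ means $R/2<r\le R$.

The Ramanujan sums $c_q(n)=\sum_{a\in(\ZZ/q\ZZ)^\times}e(an/q)$ satisfy $|c_q(n)|\le\gcd(q,n)$. We write $\rad(v)$ for the product of the primes dividing $v$, and call $v$ \emph{powerful} if $\rad(v)^2\mid v$. We use the divisor bound freely, together with the elementary estimates
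\begin{equation}\label{elem}
\sum_{v\le U}\frac1{\rad(v)}\lesssim U^\eps,\qquad\sum_{\substack{v\le U\\v\text{ powerful}}}v^{-1/2}\lesssim\log(2U).
\end{equation}

For $K\in\ell^1(\ZZ^k)$ we put $\widehat K(\xi)=\sum_yK(y)e(y\cdot\xi)$, and similarly on $\RR^k$. For a periodic function $\Theta$ we denote its mean by $\EE\Theta$, and put $\widehat\Theta(\theta)=\EE[\Theta(y)e(y\cdot\theta)]$ for $\theta\in(\QQ/\ZZ)^k$. The order of $\theta$ is denoted by $\den\theta$.

\subsection{Reductions: transference and signs}\label{sec:red}
By Calder\'on's principle \cite{Cald}, maximal inequalities for convolutions on $\ZZ^k$ transfer to every system. Define
\[
K_\lambda(y):=N^{m-k}w(y)\ind{\Sigma_\lambda\cap\NN^k}(y),\qquad\NN=\{1,2,\dots\}.
\]
The function $N^{m-k}w\ind{\Sigma_\lambda}$ is the sum of the $2^k$ reflections of $K_\lambda$ and a term supported on the coordinate hyperplanes. By \eqref{hua} below, that term has $\ell^1$ norm $O(N^{-1/2})$, which is summable along a lacunary sequence. Hence Theorem~\ref{thm:pos} follows from the next statement.

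\begin{theorem}\label{thm:Z}
Let $\Lambda\subset\NN$ be a lacunary sequence. For every $s>s_k$,
\[
\big\|\sup_{\lambda\in\Lambda}|K_\lambda*f|\big\|_{\ell^s(\ZZ^k)}\lesssim\|f\|_{\ell^s(\ZZ^k)}.
\]
\end{theorem}

\subsection{The continuous maximal function and the sampling principle}
Let $\sigma$ be the surface measure on $\{x\in[0,1]^k:F(x)=1\}$ divided by $|\nabla F|$, and let $\sigma_N$ be its image under $x\mapsto Nx$. By Fourier inversion,
\begin{equation}\label{sigma}
\widehat\sigma(\eta)=\int_\RR e(-\beta)\prod_{i=1}^kI(\beta,\eta_i)\,d\beta,\qquad I(\beta,\eta):=\int_0^1e(\beta x^m+\eta x)\,dx.
\end{equation}
Van der Corput's lemma gives $|I(\beta,\eta)|\lesssim(1+|\beta|+|\eta|)^{-1/m}$. Since $k-1>m$, we get
\begin{equation}\label{decay}
|\widehat\sigma(\eta)|\lesssim(1+|\eta|)^{-1/m}.
\end{equation}
By the theorem of Duoandikoetxea and Rubio de Francia \cite{DR} on lacunary dilates of measures with Fourier decay,
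\begin{equation}\label{lac}
\big\|\sup_{\lambda\in\Lambda}|\sigma_N*h|\big\|_{L^u(\RR^k)}\lesssim\|h\|_{L^u(\RR^k)},\qquad1<u<\infty.
\end{equation}

We use the sampling principle \cite[Corollary 2.1]{MSW} in the following form. Let $W\in\NN$, and let $(\mathfrak m_j)$ be multipliers supported in $W^{-1}(-\frac12,\frac12)^k$ whose maximal operator has norm at most $A$ on $L^2(\RR^k)$. Then the maximal operator of the multipliers $\sum_{\theta\in W^{-1}\ZZ^k}\mathfrak m_j(\xi-\theta)$ has norm at most $C_kA$ on $\ell^2(\ZZ^k)$.

\section{Preliminaries}
\subsection{General results}
Let $\nu_p(y):=\prod_{i>k'}\frac p{p-1}\ind{p\nmid y_i}$. For $\alpha\in\QQ/\ZZ$ and $\theta\in(\QQ/\ZZ)^k$ with a common denominator $W$, put
\[
G(\alpha,\theta):=\EE\Big[e(\alpha F(y)+\theta\cdot y)\prod_{p\mid W}\nu_p(y)\Big].
\]
This does not depend on the choice of $W$. It factors over the primes, and also over the coordinates as $\prod_iG_i(\alpha,\theta_i)$.

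Let $E_i(\alpha,\xi)$ be the sum of $e(\alpha y^m+\xi y)$ over $1\le y\le N$ if $i\le k'$, and the sum of $e(\alpha p^m+\xi p)\log p$ over $p\le N$ if $i>k'$. We need three known facts about these sums.

\smallskip\noindent\textbf{Weyl's inequality} (\cite[Theorem 2]{Troj}, \cite[Section 3.1]{MS}, and partial summation). For every $B>0$ and every sufficiently large $b$,
\begin{equation}\label{weyl}
|E_i(\alpha,\xi)|\lesssim N(\log N)^{-B}
\end{equation}
whenever there is a reduced fraction $a/q$ with $q\ge(\log N)^b$ such that either $|\alpha-a/q|\le q^{-2}$ and $q\le N^m(\log N)^{-b}$, or $|\xi-a/q|\le q^{-2}$ and $q\le N(\log N)^{-b}$.

\smallskip\noindent\textbf{Mean value estimate.} There is $C_m>0$ such that, uniformly in $\xi$,
\begin{equation}\label{hua}
\int_0^1|E_i(\alpha,\xi)|^{k_m-1}\,d\alpha\lesssim N^{k_m-1-m}(\log N)^{C_m}.
\end{equation}
Since $k_m-1$ is even, orthogonality reduces this to the unweighted sum over the integers with $\xi=0$. That case is Hua's inequality \cite[Theorem 4]{Hua} for the exponent $2^m$. For the exponent $m^2+m+2$ it follows from Vinogradov's mean value theorem above the critical exponent \cite{BDG}.

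\smallskip\noindent\textbf{Major arc approximation.} Suppose that the denominators of $\alpha,\theta\in\QQ$ and the numbers $N^m|\beta|$, $N|\eta|$ are bounded by a fixed power of $\log N$. The Siegel--Walfisz theorem and partial summation give, for some $c>0$,
\begin{equation}\label{SW}
E_i(\alpha+\beta,\theta+\eta)=NG_i(\alpha,\theta)I(N^m\beta,N\eta)+O\big(Ne^{-c\sqrt{\log N}}\big).
\end{equation}

The next lemma is a standard $p$-adic stationary phase estimate. We keep track of the valuation of the variable.

\begin{lemma}\label{lem:gauss}
Let $j\ge1$, $p\nmid a$, $g\mid p^j$ and $\theta\in\ZZ[1/p]$. Then, with $y$ ranging over $\ZZ$,
\[
\Big|\EE\big[\ind{\gcd(y,p^j)=g}\,e(ay^m/p^j+\theta y)\big]\Big|\lesssim\frac1g\Big(\frac{\gcd(p^j,g^m)}{p^j}\Big)^{1/2}\le p^{-j/m}.
\]
\end{lemma}
\begin{proof}
First let $g=1$. If $\theta$ has denominator $p^l$ with $l>j$, translating $y$ by $p^{l-1}$ shows that the mean is zero. So let $\theta=b/p^j$. For $j=1$, use Weil's bound if $p>m$ and the trivial bound otherwise.

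For $j\ge2$ put $h=\lfloor j/2\rfloor$. Averaging over translations by multiples of $p^{j-h}$ restricts $y$ to the units satisfying $may^{m-1}+b\equiv0\pmod{p^h}$. These form $O(1)$ classes modulo $p^h$, so the mean is $O(p^{-h})$. This suffices if $j$ is even or $p\le m$. Otherwise write $y=y_0+p^hz$ in each class. Up to a constant, the phase is $(c_1z+c_2z^2)/p$ modulo $1$, where $c_1\in\ZZ$ and $c_2=\binom m2ay_0^{m-2}$ is a unit. The quadratic Gauss sum supplies the missing factor $p^{-1/2}$.

For general $g$, the bound is trivial if $p^j\mid g^m$. Otherwise substitute $y=gy'$ and apply the case $g=1$ with modulus $p^j/g^m$. The last inequality holds because $\gcd(p^j,g^m)\le\min\{p^j,g^m\}$.
\end{proof}

Summing over $g$ and multiplying over primes and coordinates, we obtain for reduced $a/q$
\begin{equation}\label{G}
|G(a/q,\theta)|\lesssim q^{-k/m+\eps}.
\end{equation}
As $k\ge2m+1$, the singular series
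\[
\fS_\lambda(\theta):=\sum_{\alpha\in\QQ/\ZZ}e(-\alpha\lambda)G(\alpha,\theta)
\]
converges absolutely, and uniformly in $\lambda$ and $\theta$. The bound \eqref{G} with $k''=0$ and $\theta=0$ also gives
\begin{equation}\label{dens}
\EE\,\ind{d\mid F(y)-\lambda}\lesssim\frac1d\sum_{q\mid d}q^{1-k/m+\eps}\lesssim\frac1d.
\end{equation}

\subsection{Decomposition of the singular series}
The factor of $\fS_\lambda(\theta)$ at $p$ is the Fourier coefficient, at the $p$-primary part of $\theta$, of the series $\sum_{j\ge0}\nu_p\,c_{p^j}(F-\lambda)$. Put $z_p:=\EE[\nu_pc_p(F-\lambda)]$. By Lemma~\ref{lem:gauss}, $|z_p|\lesssim p^{1-k/2}\le p^{-3/2}$. We rearrange the series as
\begin{equation}\label{local}
(1+z_p)+(\nu_p-1)+\big(\nu_pc_p(F-\lambda)-z_p\big)+\sum_{j\ge2}\nu_pc_{p^j}(F-\lambda).
\end{equation}
The second and third terms have mean zero. We split the terms with $j\ge2$ further, according to the values of $\gcd(y_i,p^j)$.

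Multiplying out over all primes leads to indices $\fa=(r,q,v,g)$ with the following properties:
\begin{itemize}
\item $r,q,v\in\NN$ are pairwise coprime, $r$ is squarefree and $v$ is powerful;
\item $g=(g_1,\dots,g_k)$ consists of divisors of $v$, and every prime factor of $v$ divides $g_1\cdots g_k$.
\end{itemize}
We write $W=rqv$ and $q=q_1q_2$, where $q_1$ is the product of the primes dividing $q$ exactly once. The term with index $\fa$ is the $W$-periodic function
\begin{align*}
\Theta_{\lambda,\fa}(y):={}&\prod_{p\nmid W}(1+z_p)\prod_{p\mid r}(\nu_p(y)-1)\prod_{p\mid q_1}\big(\nu_p(y)c_p(F(y)-\lambda)-z_p\big)\\
&\times c_{q_2v}(F(y)-\lambda)\prod_{p\mid q_2v}\nu_p(y)\prod_{i=1}^k\ind{\gcd(y_i,q_2v)=g_i}.
\end{align*}
Thus $r$ records the sieving of the prime variables, and $v$ collects the higher prime powers at which some coordinate fails to be a unit. Define
\[
A(v,g):=\frac v{g_1\cdots g_k},\qquad B(v,g):=v\prod_{i=1}^k\frac1{g_i}\Big(\frac{\gcd(v,g_i^m)}v\Big)^{1/2}\le v^{1-k/m}.
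\]

\begin{lemma}\label{lem:theta}
The following statements hold.
\begin{itemize}
\item[(a)] For all $y\in\ZZ^k$,
\[
|\Theta_{\lambda,\fa}(y)|\lesssim W^\eps\,\frac{\gcd(r,y_1\cdots y_k)}r\,\gcd(q,F(y)-\lambda)\,v\prod_i\ind{g_i\mid y_i}.
\]
\item[(b)] $\Theta_{\lambda,\fa}$ is a linear combination, with bounded coefficients, of at most $qv$ functions $\Theta_{\fa,a}$ that are $W$-periodic and independent of $\lambda$. They satisfy
\[
|\widehat\Theta_{\fa,a}(\theta)|\lesssim W^\eps r^{-1}q^{-k/2}v^{-1}B(v,g),
\]
and $\widehat\Theta_{\fa,a}(\theta)=0$ unless $rq_1\mid\den\theta$ and $\den\theta\mid W$.
\item[(c)] There is $c>0$ such that, uniformly in $\lambda$ and $\theta$,
\[
\fS_\lambda(\theta)=\sum_{\fa:\ r,q,v\le L}\widehat\Theta_{\lambda,\fa}(\theta)+O(L^{-c}).
\]
\item[(d)] $A(v,g)^{k-3}B(v,g)^2\le\rad(v)^{-(k-1)}$.
\end{itemize}
\end{lemma}
\begin{proof}
The product of the factors $1+z_p$ is bounded, and $|\nu_p(y)-1|\lesssim\gcd(p,y_1\cdots y_k)/p$. Together with the bound for Ramanujan sums this gives (a).

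For (b), expand the Ramanujan sums, including those inside $z_p$ for $p\mid q_1$. The coefficients are $e(-a\lambda/qv)\prod_{p\nmid W}(1+z_p)$ with $a\in(\ZZ/qv\ZZ)^\times$. The Fourier coefficients of $\nu_p-1$ are at most $1/(p-1)$ in modulus. Lemma~\ref{lem:gauss} bounds those of the other factors, coordinate by coordinate. The factors at primes $p\mid rq_1$ have mean zero, which gives the support condition.

For (c), fix $\theta$. By (b), $|\widehat\Theta_{\lambda,\fa}(\theta)|\lesssim W^\eps r^{-1}q^{-3/2}v^{-1-1/m}$. For a non-zero term, $r$ is the part of $\den\theta$ coprime to $qv$, so it is determined by $q$ and $v$. There are $O(v^\eps)$ choices of $g$. Hence the series over $\fa$ converges absolutely, with tail $O(L^{-c})$. By \eqref{local} its sum is $\fS_\lambda(\theta)$.

The left side of (d) equals
\[
\frac1v\prod_{i=1}^k\frac{\gcd(v,g_i^m)}{g_i^{k-1}}.
\]
Fix $p\mid v$ and choose $i$ with $p\mid g_i$. The $i$-th factor together with $1/v$ contributes at most $p^{-(k-1)}$ at $p$. Every other factor contributes at most $1$, because $m\le k-1$.
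\end{proof}

\subsection{Multipliers for the averaging operators}
Fix a smooth $\chi\colon\RR^k\to[0,1]$ that equals $1$ for $|\eta|_\infty\le1$ and vanishes for $|\eta|_\infty\ge2$. Let $\chi_1=\chi$, and $\chi_D(\eta)=\chi(\eta/D)-\chi(2\eta/D)$ for $D\ge2$. Define $\phi_D$ by $\widehat\phi_D=\widehat\sigma\chi_D$, and put $\phi_{N,D}(y)=N^{-k}\phi_D(y/N)$. For $\ft=(R,Q,D,v,g)$ let $|\ft|=\max\{R,Q,D,v\}$ and
\[
T_\lambda^\ft(y):=\phi_{N,D}(y)\sum_{r\sim R,\ q\sim Q}\Theta_{\lambda,(r,q,v,g)}(y),\qquad M_\lambda^L:=\sum_{|\ft|\le L}T_\lambda^\ft.
\]
Here the first sum runs over those $r,q$ for which $(r,q,v,g)$ is an index. By Poisson summation,
\begin{equation}\label{model}
\widehat{M_\lambda^L}(\xi)=\sum_{\theta\in\QQ^k}\Big(\sum_{\fa:\ r,q,v\le L}\widehat\Theta_{\lambda,\fa}(\theta)\Big)\widehat\sigma(N(\xi-\theta))\,\chi\big(N(\xi-\theta)/L\big).
\end{equation}

\begin{proposition}\label{prop:approx}
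Let $B>0$, let $C$ be sufficiently large in terms of $B$, and let $L=L_\lambda$ be the least power of two that is at least $(\log N)^C$. Then, for large $\lambda$,
\begin{equation}\label{approx}
\sup_{\xi\in\TT^k}\big|\widehat{K_\lambda}(\xi)-\widehat{M_\lambda^L}(\xi)\big|\lesssim(\log N)^{-B}.
\end{equation}
Moreover, for each fixed $\theta\in\QQ^k$,
\begin{equation}\label{rational}
\widehat{K_\lambda}(\theta)=\fS_\lambda(\theta)\widehat\sigma(0)+o(1)\qquad\text{as }\lambda\to\infty.
\end{equation}
In particular $\|K_\lambda\|_{\ell^1}\lesssim1$.
\end{proposition}
\begin{proof}
We start from
\[
\widehat{K_\lambda}(\xi)=N^{m-k}\int_0^1e(-\alpha\lambda)\prod_{i=1}^kE_i(\alpha,\xi_i)\,d\alpha.
\]
By H\"older's inequality, \eqref{hua} and \eqref{dim}, a set of $\alpha$ on which one of the factors satisfies \eqref{weyl} with exponent $B+C_m$ contributes $O((\log N)^{-B})$. Put $H=L^4$.

Suppose that some $\xi_i$ is not within $H/N$ of a fraction with denominator at most $H$. Dirichlet's theorem and \eqref{weyl} then show that $E_i$ is small for all $\alpha$. The function \eqref{model} vanishes at such $\xi$, so \eqref{approx} holds there.

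Otherwise $\xi=\theta+\eta$, where each $\theta_i$ has denominator at most $H$ and $|\eta|_\infty\le H/N$. By Dirichlet's theorem and \eqref{weyl} again, we may restrict $\alpha$ to the disjoint arcs $|\alpha-a/q|\le H/N^m$ with $q\le H$. Their total length is $O(H^3N^{-m})$. So \eqref{SW} gives
\[
\widehat{K_\lambda}(\xi)=\sum_{q\le H}\sum_{a\in(\ZZ/q\ZZ)^\times}e(-a\lambda/q)G(a/q,\theta)\int_{-H}^He(-\beta)\prod_iI(\beta,N\eta_i)\,d\beta+O\big((\log N)^{-B}\big).
\]
Completing the sum by \eqref{G} and the integral by \eqref{sigma} costs a negative power of $H$. Hence
\[
\widehat{K_\lambda}(\xi)=\fS_\lambda(\theta)\widehat\sigma(N\eta)+O\big((\log N)^{-B}\big),
\]
which contains \eqref{rational}. Only the term with this $\theta$ can be non-zero in \eqref{model}. By Lemma~\ref{lem:theta}(c) and \eqref{decay}, it differs from $\fS_\lambda(\theta)\widehat\sigma(N\eta)$ by $O(L^{-c}+L^{-1/m})$. This proves \eqref{approx} for large $C$.
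\end{proof}

\subsection{Parameters}
From now on we fix the lacunary sequence $\Lambda$ and a small $\delta>0$. For a large power of two $U$ put
\[
\Lambda_U:=\{\lambda\in\Lambda:\log N\ge U^\delta\}.
\]
The set $\Lambda\setminus\Lambda_U$ has $O(U^\delta)$ elements. For $\lambda\in\Lambda_U$, the number $N$ exceeds any fixed power of $U$ once $U$ is large enough.

\section{Proof of Theorem~\ref{thm:Z}}
We show that $M_\lambda^U$ is almost bounded at the critical exponent, and that $K_\lambda-M_\lambda^U$ is small on $\ell^2$. Both facts rest on two estimates for the kernels $T_\lambda^\ft$.

\subsection{The estimate on $\ell^2$}
\begin{lemma}\label{lem:two}
Let $\ft=(R,Q,D,v,g)$ and $P=RQv$. With the supremum taken over $\lambda\in\Lambda$ such that $N\ge8DP^2$,
\[
\big\|\sup_\lambda|T_\lambda^\ft*f|\big\|_{\ell^2}\lesssim P^\eps R^{-1/2}Q^{(3-k)/2}D^{-1/m}B(v,g)\|f\|_{\ell^2}.
\]
\end{lemma}
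\begin{proof}
On $L^2(\RR^k)$ the operator $h\mapsto\sup_\lambda|\phi_{N,D}*h|$ has norm $O(D^{-1/m})$. For $D=1$ this follows from the Hardy--Littlewood theorem. For $D\ge2$ it follows from Plancherel's theorem, since \eqref{decay} and lacunarity give $\sum_\lambda|\widehat\phi_D(N\eta)|^2\lesssim D^{-2/m}$.

The cubes $\mathcal C_\theta=\{\xi:|\xi-\theta|_\infty<\frac12P^{-2}\}$ with $\den\theta\le P$ are pairwise disjoint, and $\mathcal C_\theta$ contains the support of $\widehat\phi_D(N(\cdot-\theta))$. Fix $r\sim R$ and $q\sim Q$, and let $\fa=(r,q,v,g)$. Let $f_{r,q}$ be obtained by restricting $\widehat f$ to the cubes $\mathcal C_\theta$ for which $rq_1\mid\den\theta$ and $\den\theta\mid W$. The multiplier of the kernel $\Theta_{\fa,a}\phi_{N,D}$ factors as
\[
\Big(\sum_{\theta\in W^{-1}\ZZ^k}\widehat\phi_D(N(\xi-\theta))\Big)\Big(\sum_\theta\widehat\Theta_{\fa,a}(\theta)\ind{\mathcal C_\theta}(\xi)\Big).
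\]
We apply the sampling principle to the first factor and Plancherel's theorem to the second, which does not depend on $\lambda$. Summing over $a$ and using Lemma~\ref{lem:theta}(b), we get
\begin{equation}\label{single}
\big\|\sup_\lambda|(\Theta_{\lambda,\fa}\phi_{N,D})*f|\big\|_{\ell^2}\lesssim P^\eps R^{-1}Q^{1-k/2}D^{-1/m}B(v,g)\|f_{r,q}\|_{\ell^2}.
\end{equation}

Now fix $q_2$. There are at most $RQ/q_2$ pairs $(r,q_1)$. Each cube $\mathcal C_\theta$ is used by only $O(P^\eps)$ of them, because $rq_1\mid\den\theta$. The Cauchy--Schwarz inequality therefore gives
\[
\sum_{r,q_1}\|f_{r,q}\|_{\ell^2}\lesssim P^\eps(RQ/q_2)^{1/2}\|f\|_{\ell^2}.
\]
We sum over the powerful numbers $q_2\le Q$ by \eqref{elem}, and combine the result with \eqref{single}.
\end{proof}

\subsection{The estimate near $\ell^1$}
\begin{lemma}\label{lem:one}
Let $1<u<2$ and $\eps>0$. If $U$ is large and $|\ft|\le U$, then
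\[
\big\|\sup_{\lambda\in\Lambda_U}|T_\lambda^\ft*f|\big\|_{\ell^u}\lesssim U^\eps Q\,A(v,g)\|f\|_{\ell^u}.
\]
\end{lemma}
\begin{proof}
We have $|\phi_{N,D}|\lesssim\rho_N$, where
\[
\rho_N(y):=\int(D/N)^k\big(1+D|y-x|/N\big)^{-k-1}\,d\sigma_N(x).
\]
The function $\rho_N$ has bounded integral, and is constant up to a bounded factor on every cube of side $N/U$.

Let $\tau_U(n)$ be the number of positive divisors of $n$ not exceeding $U$. Then
\[
\sum_{r\sim R}\frac{\gcd(r,n)}r\le2\tau_U(n),\qquad\sum_{q\sim Q}\gcd(q,n)\le Q\tau_U(n).
\]
Put $\Gamma=g_1\ZZ\times\dots\times g_k\ZZ$ and $\omega_\lambda(y)=\tau_U(y_1\cdots y_k)\,\tau_U(F(y)-\lambda)$. Lemma~\ref{lem:theta}(a) yields
\begin{equation}\label{kernel}
|T_\lambda^\ft(y)|\lesssim U^\eps Qv\,\omega_\lambda(y)\ind\Gamma(y)\rho_N(y).
\end{equation}

Choose an integer $h>k/\eps$ whose conjugate exponent $h'$ is less than $u$. Each of the conditions $d\mid y_1\cdots y_k$ and $d\mid F(y)-\lambda$ defines a $d$-periodic set of density $O(d^{-1+\eps'})$, for any $\eps'>0$. For the second condition this is \eqref{dens}. So on a cube of side at least $U^{2h}$, the mean of the $2h$-th power of either factor of $\omega_\lambda$ is
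\[
\lesssim\sum_{d_1,\dots,d_{2h}\le U}\lcm(d_1,\dots,d_{2h})^{-1+\eps'}\lesssim\sum_{d\le U^{2h}}d^{-1+2\eps'}\lesssim U^\eps,
\]
provided $\eps'$ is small. Since $N/U\ge U^{2h}$, we obtain $\sum_y\omega_\lambda(y)^h\rho_N(y)\lesssim U^\eps$, uniformly in $\lambda\in\Lambda_U$. H\"older's inequality and \eqref{kernel} now give
\begin{equation}\label{holder}
|T_\lambda^\ft*f|\lesssim U^{2\eps}Qv\,\big((\ind\Gamma\rho_N)*|f|^{h'}\big)^{1/h'}.
\end{equation}

Convolution with $\ind\Gamma\rho_N$ acts separately on each coset of $\Gamma$. Extend the restriction of $|f|^{h'}$ to one coset to a function $\tilde f$ on $\RR^k$ that is constant on the boxes $x+\prod_i[0,g_i)$. These boxes have sides at most $U\le N/U$. Hence, at every point of the box at $x$,
\[
\big((\ind\Gamma\rho_N)*|f|^{h'}\big)(x)\lesssim\frac{\rho_N*\tilde f}{g_1\cdots g_k}\lesssim\frac{\sigma_N*M_{\rm HL}\tilde f}{g_1\cdots g_k},
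\]
where $M_{\rm HL}$ is the Hardy--Littlewood maximal operator. We apply \eqref{lac} with exponent $u/h'>1$ and sum over the cosets. By \eqref{holder}, the norm in the lemma is
\[
\lesssim U^{2\eps}Qv\,(g_1\cdots g_k)^{-1/h'}\|f\|_{\ell^u}\le U^{3\eps}Q\,A(v,g)\|f\|_{\ell^u},
\]
because $(g_1\cdots g_k)^{1/h}\le U^{k/h}\le U^\eps$.
\end{proof}

\subsection{Low and high complexity}
\begin{proposition}\label{prop:split}
There is $c>0$, depending only on $k$ and $m$, such that for all large $U$
\begin{align}
\big\|\sup_{\lambda\in\Lambda_U}|M_\lambda^U*f|\big\|_{\ell^{s_k}}&\lesssim U^\delta\|f\|_{\ell^{s_k}},\label{low}\\
\big\|\sup_{\lambda\in\Lambda_U}|(K_\lambda-M_\lambda^U)*f|\big\|_{\ell^2}&\lesssim U^{-c}\|f\|_{\ell^2}.\label{high}
\end{align}
\end{proposition}
\begin{proof}
Let $|\ft|\le U$. We interpolate between Lemmas~\ref{lem:one} and~\ref{lem:two}. Since
\[
\frac1{s_k}=\frac{k-3}{k-1}\cdot1+\frac2{k-1}\cdot\frac12,
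\]
the interpolation weights tend to $\frac{k-3}{k-1}$ and $\frac2{k-1}$ as $u\to1$. The bounds in both lemmas lie between fixed powers of $U$, so replacing the weights by their limits costs only $U^\eps$ when $u$ is close to $1$. Thus the maximal operator of $T_\lambda^\ft$ has norm on $\ell^{s_k}$
\[
\lesssim U^\eps\big(QA(v,g)\big)^{\frac{k-3}{k-1}}\big(Q^{\frac{3-k}2}B(v,g)\big)^{\frac2{k-1}}\le\frac{U^\eps}{\rad(v)}.
\]
The powers of $Q$ have cancelled, and the last step is Lemma~\ref{lem:theta}(d). There are $O(\log^3U)$ choices of $R,Q,D$ and $O(U^\eps)$ choices of $g$ for each $v$. Summing over $v$ by \eqref{elem} proves \eqref{low}.

For \eqref{high}, apply Proposition~\ref{prop:approx} with $B\ge1/\delta+1$ and $C\ge1/\delta$. Then $L_\lambda\ge U$ on $\Lambda_U$, and
\[
K_\lambda-M_\lambda^U=(K_\lambda-M_\lambda^{L_\lambda})+\sum_{U<|\ft|\le L_\lambda}T_\lambda^\ft.
\]
By \eqref{approx} and lacunarity, the maximal operator of the first term has norm on $\ell^2$
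\[
\lesssim\Big(\sum_{\lambda\in\Lambda_U}(\log N)^{-2B}\Big)^{1/2}\lesssim U^{-1}.
\]
If $|\ft|\le L_\lambda$, then $8DP^2\le8L_\lambda^7\le N$, so Lemma~\ref{lem:two} applies. The second term therefore contributes
\[
\lesssim\sum_{|\ft|>U}(RQv)^\eps R^{-1/2}Q^{-1}D^{-1/m}v^{-1-1/m}\lesssim U^{-c}.\qedhere
\]
\end{proof}

\subsection{End of the proof}
Let $E\subset\ZZ^k$ be finite and let $t>0$ be small. Choose $U\approx t^{-1/c}$. For $\lambda\in\Lambda\setminus\Lambda_U$ we use $\|K_\lambda\|_{\ell^1}\lesssim1$, and for $\lambda\in\Lambda_U$ we use Proposition~\ref{prop:split}. Chebyshev's inequality gives
\[
\Big|\Big\{\sup_{\lambda\in\Lambda}K_\lambda*\ind E>t\Big\}\Big|\lesssim\Big(\frac{U^\delta}t+\frac{U^{\delta s_k}}{t^{s_k}}+\frac{U^{-2c}}{t^2}\Big)|E|\lesssim t^{-s_k(1+\delta/c)}|E|.
\]
The maximal function of $\ind E$ is bounded, so this estimate extends to all $t>0$. As $\delta$ is arbitrary, the maximal operator is of restricted weak type $(s,s)$ for every $s>s_k$. Interpolation with the bound on $\ell^\infty$ proves Theorem~\ref{thm:Z}, and with it Theorem~\ref{thm:pos}. \qed

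\subsection{Pointwise convergence}\label{sec:conv}
We prove statement (iii) of Corollary~\ref{cor} for $s>s_k$. By Theorem~\ref{thm:pos}, it suffices to treat a bounded $f$ with mean zero. By Section~\ref{sec:red}, it suffices to show that $\sum_yK_\lambda(y)f(S^yx)\to0$ almost everywhere along $\Lambda$.

Fix $U$. The operator with kernel $M_\lambda^U$ is a linear combination, with bounded coefficients, of finitely many averages
\[
N^{-k}\sum_{y\equiv b\ (\mathrm{mod}\ W)}\phi_D(y/N)f(S^yx).
\]
Approximate the Schwartz function $\phi_D$ by step functions and apply the pointwise ergodic theorem for boxes to the ergodic action of $W\ZZ^k$. It follows that these averages tend to $0$ almost everywhere. Transferring \eqref{high}, we find that $\limsup_\lambda|\sum_yK_\lambda(y)f(S^yx)|$ has $L^2$ norm $O(U^{-c}\|f\|_{L^2})$. Now let $U\to\infty$. \qed

\section{Proof of Theorem~\ref{thm:neg}}
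\subsection{Local densities}\label{sec:dens}
For a function $h$ on $\ZZ^k$ whose period is a power of $p$, put
\[
\mu_{\lambda,p}(h):=\sum_{j\ge0}\EE\big[h\nu_pc_{p^j}(F-\lambda)\big]=\lim_{j\to\infty}p^j\,\EE\big[h\nu_p\ind{p^j\mid F-\lambda}\big].
\]
This is a positive functional. Suppose that $h=\prod_ph_p$, where $h_p$ has period a power of $p$ and $h_p=1$ for all but finitely many $p$. Expanding $h$ in its finite Fourier series and using \eqref{rational}, we get
\begin{equation}\label{equi}
\sum_yK_\lambda(y)h(y)=\widehat\sigma(0)\prod_p\mu_{\lambda,p}(h_p)+o(1)\qquad\text{as }\lambda\to\infty.
\end{equation}

The bound for $z_p$ and \eqref{G} give $\mu_{\lambda,p}(1)=1+O(p^{-3/2})$. Fix $p_0\ge m$ such that $\mu_{\lambda,p}(1)\ge\frac12$ for all $p>p_0$ and all $\lambda$.

For $p\le p_0$, let $p^{l}$ be the exact power of $p$ dividing $m$, and let $q_0$ be the product of the numbers $p^{2l+1}$. Suppose that $\lambda\equiv k\pmod{q_0}$ and $y_2\equiv\dots\equiv y_k\equiv1\pmod{p^{2l+1}}$. By Hensel's lemma, the congruence $F(y)\equiv\lambda\pmod{p^j}$ has a unit solution $y_1$ for every $j$. Hence $\mu_{\lambda,p}(1)\gtrsim1$. By \eqref{equi} with $h=1$,
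\[
\vartheta(\lambda)\approx\lambda^{k/m-1}\qquad\text{for all large }\lambda\equiv k\pmod{q_0}.
\]

Put $W_z=\prod_{p_0<p\le z}p$. We choose large integers $\lambda_j\equiv k\pmod{q_0}$, lacunary and growing as fast as required, that visit every residue class modulo every $W_z$ infinitely often. There are countably many requirements, and each can be met by the Chinese remainder theorem. This sequence is admissible.

\subsection{The test functions}
Define the $W_z$-periodic function
\[
f_z(x):=\prod_{p_0<p\le z}\big(1+p^{k-2}\ind{x\in p\ZZ^k}\big).
\]
Since $(k-2)s_k=k-1$, Mertens' theorem gives
\begin{equation}\label{norm}
\EE f_z^{s_k}\le\prod_{p_0<p\le z}\Big(1+\frac{(1+p^{2-k})^{s_k}}p\Big)\lesssim\log z.
\end{equation}

Fix $x\in\ZZ^k$, and let $\lambda$ be a term of our sequence with $\lambda\equiv F(x)\pmod{W_z}$. If $p\mid W_z$ and $p\nmid x_1\cdots x_k$, then $x$ is a non-singular solution of $F\equiv\lambda\pmod p$. Hensel's lemma gives
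\[
\mu_{\lambda,p}(\ind{x+p\ZZ^k})=\nu_p(x)p^{1-k}\ge p^{1-k}.
\]
So the factor at $p$ in \eqref{equi}, for $h(y)=f_z(x-y)$, is at least $\mu_{\lambda,p}(1)+1/p$. At every other prime it is at least $\mu_{\lambda,p}(1)$. There are infinitely many such $\lambda$, and therefore
\[
\limsup_{j\to\infty}K_{\lambda_j}*f_z(x)\gtrsim\frac{\log z}{\Pi(x)},\qquad\Pi(x):=\prod_{p\mid W_z,\ p\mid x_1\cdots x_k}\Big(1+\frac1p\Big).
\]
Moreover $\EE\Pi\le\prod_p(1+k/p^2)\lesssim1$.

Put $\kappa=\frac1{4(k-1)}$ and $\tilde f_z=(\log z)^{3\kappa-1}f_z$. As $1/s_k=1-4\kappa$, the estimate \eqref{norm} gives
\begin{equation}\label{small}
(\EE\tilde f_z^{s_k})^{1/s_k}\lesssim(\log z)^{-\kappa}.
\end{equation}
By Markov's inequality, outside a periodic set of density $O((\log z)^{-\kappa})$ we have
\begin{equation}\label{large}
\limsup_{j\to\infty}K_{\lambda_j}*\tilde f_z\gtrsim(\log z)^{2\kappa}.
\end{equation}

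\subsection{Transfer to a free action}
Choose $z_i$ with $(\log z_i)^\kappa\ge2^i$. By periodicity, the lower bound \eqref{large} for $z=z_i$ holds, with a smaller constant, for the maximum over a finite set $J_i$ of indices $j\ge i$.

The Rokhlin lemma for free $\ZZ^k$-actions \cite{KW} provides a tower, indexed by a cube, that covers all but $2^{-i}$ of $X$. We take the side of the cube to be a multiple of $W_{z_i}$ that is much larger than $2^i\max_{j\in J_i}\lambda_j$. Define $h_i$ to be $\tilde f_{z_i}(-y)$ on the level indexed by $y$, and zero off the tower.

By \eqref{small}, $\|h_i\|_{L^{s_k}}\lesssim2^{-i}$. For non-negative functions, $\calA_\lambda$ dominates a constant multiple of the operator with kernel $K_\lambda$. Hence $\max_{j\in J_i}\calA_{\lambda_j}h_i\gtrsim4^i$ outside a set of measure $O(2^{-i})$. The function $f=\sum_ih_i$ belongs to $L^{s_k}$, and the Borel--Cantelli lemma gives $\limsup_j\calA_{\lambda_j}f=\infty$ almost everywhere. \qed

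\begin{proof}[Proof of Corollary~\ref{cor}]
For $s>s_k$, use Theorem~\ref{thm:pos} and Section~\ref{sec:conv}. For $s\le s_k$, apply Theorem~\ref{thm:neg} to a Bernoulli action, which is free and totally ergodic. The resulting function lies in $L^s$, so (i) and (iii) fail. Statement (ii) fails too, because a weak type inequality on $\ZZ^k$ would transfer to this action.
\end{proof}

\section{Remarks}
The sequence in Theorem~\ref{thm:neg} can be arbitrarily sparse, so no growth condition lowers the critical exponent. The obstruction lies in the distribution of the $\lambda_j$ modulo squarefree numbers. It is also not caused by any single modulus. One prime only forces $s\ge\frac k{k-1}$, and the larger exponent $s_k$ comes from the divergence of $\sum_p1/p$.

The condition \eqref{dim} is needed only for \eqref{hua}; the rest of the argument uses $k\ge2m+1$. Our proof does not cover spheres in $\ZZ^4$, where the minor arcs require the Kloosterman refinement, or spheres in $\ZZ^3$. We also do not know whether a restricted weak type inequality holds at $s=s_k$.

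Finally, it is natural to ask whether $s_k$ remains the critical exponent for every non-singular form in sufficiently many variables, as in the setting of \cite{Mag,CH}. The main missing step is a substitute for Lemma~\ref{lem:theta}(d), in which the valuations of the coordinates would be replaced by the degeneracy of the Hessian.

\end{document}
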